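\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CR}{\mathcal R}
\newcommand{\CK}{\mathcal K}
\newcommand{\CV}{\mathcal V}
\newcommand{\GA}{\mathfrak A}
\newcommand{\GB}{\mathfrak B}
\newcommand{\Ga}{\mathfrak a}
\newcommand{\Gt}{\mathfrak t}
\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Entanglement at a nearly flat corner]
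{Entanglement at a nearly flat corner: the Bueno--Myers--Witczak-Krempa
conjecture for lattice Dirac fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Toeplitz operators with discontinuous symbols, entanglement entropy,
Dirac points, corner function}
\subjclass[2020]{Primary 47B35; Secondary 47B10, 81P42, 82B10}

\begin{abstract}
We compute the corner function $a_\gamma(\theta)$ in the R\'enyi entanglement
entropy of two-dimensional lattice fermions with Dirac points. For all angles
it is expressed through Fredholm determinants with an explicit kernel. We
deduce that $a_\gamma(\theta)\sim\sigma_\gamma(\pi-\theta)^2$ as
$\theta\to\pi$, and find $\sigma_\gamma$ for every $\gamma>0$. For the von
Neumann entropy $\sigma_1=1/128$, which is the value conjectured by Bueno,
Myers and Witczak-Krempa in 2015.
\end{abstract}

\maketitle

\section{Introduction}

The ground state of non-interacting fermions on a periodic planar lattice is
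described by an orthogonal projection $P$ on $\ell^2(\Z^2;\C^n)$ with the kernel
\[
P(x,y)=k(x-y),\qquad
k(x)=\frac1{(2\pi)^2}\int_{\mathbb T^2}e^{ix\cdot\xi}p(\xi)\,d\xi .
\]
Let $\chi_E$ be the indicator function of a set $E\subset\R^2$. For bounded $E$
and a function $f$ with $f(0)=0$ put
\[
S(f;E)=\tr f(\chi_EP\chi_E).
\]
The R\'enyi entanglement entropy of index $\gamma>0$ is $S(h_\gamma;E)$, where
\[
h_\gamma(t)=\frac{\log(t^\gamma+(1-t)^\gamma)}{1-\gamma},\qquad
h_1(t)=-t\log t-(1-t)\log(1-t).
\]

For symbols with jumps along curves, the large scale behaviour of such traces is
the subject of Widom's formula, see \cite{Sob13}, \cite{Sob15}. We consider
symbols which are discontinuous only at finitely many \textsl{Dirac points}, as
in graphene. For a polygon $\Lambda$ the field-theoretic calculations of
\cite{CH}, \cite{CHL} predict that
\begin{equation}\label{pred:eq}
S(h_\gamma;L\Lambda)=\GB L-\log L\sum a_\gamma(\theta)+o(\log L),\qquad L\to\infty,
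\end{equation}
where the sum is over the corners and the Dirac points, and the \textsl{corner
function} $a_\gamma$ does not depend on the lattice model. Bueno, Myers and
Witczak-Krempa \cite{BMW1} conjectured that at a conformal critical point a
nearly flat corner measures the central charge $C_T$ of the stress tensor:
\begin{equation}\label{bmw:eq}
\lim_{\theta\to\pi}\frac{a_1(\theta)}{(\pi-\theta)^2}=\frac{\pi^2}{24}\,C_T .
\end{equation}
For a Dirac fermion $C_T=3/(16\pi^2)$, so the limit should be $1/128$. A version
for all $\gamma$ was proposed in \cite{BMW2}.

Within theoretical physics \eqref{bmw:eq} is well established. For free fields
it was obtained in \cite{EH} by evaluating integrals produced by the replica
method, and a derivation for general conformal field theories was given in
\cite{FLP}. Lattice numerics \cite{Hel} agree with the field-theoretic corner
function. These arguments use formal functional integrals and do not give a
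theorem about the traces $S(h_\gamma;L\Lambda)$. The closest rigorous result in
the literature is due to Bollmann \cite{Bol}. For a regularized massless Dirac
operator on cubes he finds the logarithmic term for polynomials $f$ of degree at
most three, and an upper bound for entire $f$. Polygons and smooth symbols,
for which no logarithm occurs, were studied in \cite{Pf}.

Our aim is to evaluate the corner function, and to prove \eqref{bmw:eq} and its
R\'enyi version for all lattice models with Dirac points. We make no claim about
interacting systems. Formula \eqref{pred:eq} is needed to give meaning to the
question, so its proof is included.

We start from the idea of Sobolev's paper \cite{Sob15}. The smooth part of the
boundary is compared with a model problem, while the singular part is controlled
by Schatten class bounds which are insensitive to its shape. In \cite{Sob15}
these bounds show that the singular part is negligible. Here it carries the whole
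logarithmic term, and the bounds give control that is uniform in the test
function. To compute this term we regard a corner as the intersection of two
half-planes. A Schur complement identity then expresses it through two
half-plane problems, which are solved exactly. The resulting kernel has
exponentially large cancellations. We avoid tracking them by interpolating
between its Taylor expansion in $\pi-\theta$ and the Schatten class bounds.

Several ingredients are borrowed. Representations of the entropy by logarithms,
as in Lemma \ref{rep:lem}, go back to \cite{CFH}, \cite{KL}. Monotonicity of the
corner function was derived from strong subadditivity in \cite{HT}, and
four-term combinations like \eqref{I:eq} are used in numerical work \cite{Hel}.
The solution of the half-plane problem is a one-particle form of the
Bisognano--Wichmann theorem \cite{BW}, written as a contour integral of
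Sommerfeld's type \cite{Som}.

\section{Main results}\label{main:sect}

Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices, and let
$\tau(\xi)=\xi_1\tau_1+\xi_2\tau_3$ for $\xi\in\R^2$. Denote by $\CP$ the Fourier
multiplier on $L^2(\R^2;\C^2)$ with the symbol
$p_*(\xi)=\frac12(1-\tau(\xi)/|\xi|)$.

\begin{defn}
\begin{enumerate}
\item We call $P$ a \textit{Dirac projection} if its symbol $p$ is $C^\infty$ away
from distinct points $\xi^1,\dots,\xi^J\in\mathbb T^2$, and for small $\xi\ne0$
\[
p(\xi^j+\xi)=p_j(\xi)+r_j(\xi),\qquad
|\partial^\alpha r_j(\xi)|\le C_\alpha|\xi|^{1-|\alpha|}\ \text{ for all }\alpha .
\]
Here, in a suitable orthonormal basis of $\C^n$,
$p_j(\xi)=p_*(V_j\xi)\oplus p_j^0$ with an invertible real matrix $V_j$ and a
constant projection $p_j^0$.
\item A \textit{lattice polygon} is a region $\Lambda$ bounded by a simple closed
broken line with vertices in $\Z^2$. Each open side lies either in $\Lambda$ or in
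its complement. For a vertex $v$ we denote by $\theta_{v,j}\in(0,2\pi)$ the
interior angle of the polygon $(V_j^{T})^{-1}\Lambda$ at the image of $v$.
\end{enumerate}
\end{defn}

The half-filled honeycomb lattice gives a Dirac projection with $J=2$. For any
invertible $V$, an example with $J=1$ and $V_1=V$ is the negative spectral
projection of
\begin{equation}\label{model:eq}
\tau\bigl(V(\sin\xi_1,\sin\xi_2)\bigr)+(2-\cos\xi_1-\cos\xi_2)\tau_2 .
\end{equation}
The scaling parameter $L$ is always a positive integer. The first theorem
defines the corner function.

\begin{thm}\label{corner:thm}
For every $\gamma>0$ there is a function $a_\gamma(\theta)=a_\gamma(2\pi-\theta)$
such that for any Dirac projection $P$ and any lattice polygon $\Lambda$
\[
S(h_\gamma;L\Lambda)=\GB_\gamma L-\log L\sum_v\sum_{j=1}^Ja_\gamma(\theta_{v,j})+o(\log L),
\]
as $L\to\infty$, with some $\GB_\gamma=\GB_\gamma(P,\Lambda)$.
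\end{thm}

Our main result is the following.

\begin{thm}\label{main:thm}
For every $\gamma>0$ we have $a_\gamma(\theta)/(\pi-\theta)^2\to\sigma_\gamma$ as
$\theta\to\pi$, where
\begin{equation}\label{sigma:eq}
\sigma_\gamma=\frac{\gamma}{2\pi(\gamma-1)}\int_0^\infty
\omega^2\Bigl(\frac{\tanh\pi\gamma\omega}{\tanh\pi\omega}-1\Bigr)d\omega
\quad(\gamma\ne1),\qquad \sigma_1=\frac1{128}.
\end{equation}
If $\gamma\le1$, then $a_\gamma$ is positive and non-increasing on $(0,\pi)$.
\end{thm}

For instance, $\sigma_2=1/(64\pi)$, in agreement with \cite{EH}.

Both theorems are derived from the corresponding facts for the functions
\begin{equation}\label{fs:eq}
f_s(t)=\log\bigl(1+\mu t(1-t)\bigr),\qquad |\im s|<\pi .
\end{equation}
Throughout the paper
\[
\lambda=e^s-1,\qquad \mu=\lambda^2e^{-s}=4\sinh^2(s/2),\qquad \nu=s/2\pi .
\]
Let $s>0$, $0<\theta<\pi$ and $\e=\pi-\theta$. Introduce the half-plane
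$H=\{x_2>0\}$ and the sectors
\begin{equation}\label{sectors:eq}
W_1=\{0<\arg x<\e\},\quad W_0=\{\e<\arg x<\pi\},\quad W_2=\{\pi<\arg x<\pi+\e\}.
\end{equation}
Let $\mathbf e=(-\sin\frac\e2,\cos\frac\e2)$, and let $x^*$ be the reflection of $x$
in the line $\R\mathbf e$. The unitary involution
$(\CR u)(x)=\tau(\mathbf e)u(x^*)$ commutes with $\CP$. The reflection preserves
$W_0$ and interchanges $W_1$ and $W_2$. Define
\begin{equation}\label{KG:eq}
K=\lambda\chi_{H^c}\CP\chi_H(1+\lambda\chi_H\CP\chi_H)^{-1},\qquad
G=\CR\chi_{W_2}K\chi_{W_1}.
\end{equation}
The kernel of $K$ is computed in Lemma \ref{K:lem}. For an operator $Z$ commuting
with dilations, its trace per unit of $\log|x|$ is
\[
\Tr_0Z=\tr\bigl(\chi_{\{1\le|x|<e\}}Z\chi_{\{1\le|x|<e\}}\bigr).
\]
The coefficient that we need is $-\log\det(1-G^2)$ relative to this trace:
\begin{equation}\label{a:eq}
\Ga(s,\theta)=\Ga(s,2\pi-\theta)=\sum_{m=1}^\infty\frac1m\Tr_0G^{2m}.
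\end{equation}

\begin{thm}\label{det:thm}
For $s>0$ the series \eqref{a:eq} converges, and its sum is non-negative and
non-increasing in $\theta\in(0,\pi)$. It extends analytically to the strip
$|\im s|<\pi$. For all $s$ in this strip, any Dirac projection and any lattice
polygon,
\[
S(f_s;L\Lambda)=\GB(f_s)L-\log L\sum_v\sum_{j=1}^J\Ga(s,\theta_{v,j})+o(\log L).
\]
\end{thm}

\begin{thm}\label{flat:thm}
For $|\im s|<\pi$ we have
\begin{equation}\label{flat:eq}
\lim_{\theta\to\pi}\frac{\Ga(s,\theta)}{(\pi-\theta)^2}
=\varsigma(s):=\frac{\nu(1+4\nu^2)\tanh\pi\nu}{12\pi}.
\end{equation}
Moreover, for every $\eta>0$, all $s>0$ and $\pi/2\le\theta<\pi$,
\begin{equation}\label{dom:eq}
\Ga(s,\theta)\le C_\eta\min(s^2,1)\,e^{\eta s}(\pi-\theta)^2 .
\end{equation}
\end{thm}

The function $a_\gamma$ is an explicit integral of $\Ga(s,\theta)$ over $s$, see
\eqref{agamma:eq}. Theorem \ref{det:thm} is proved in Sect.~\ref{corner:sect}, and
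the other three theorems in Sect.~\ref{proof:sect}.

\section{Auxiliary results}

\subsection{Notation. The kernel}
The constants $C,c>0$ never depend on $L$, on the scale $R$ used below, or on the
test function in bounds where its norm is displayed. We write $s_k(\cdot)$ for
singular values, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and
$\langle x\rangle=1+|x|$.

Let $P_j$ be the Fourier multiplier on $L^2(\R^2;\C^n)$ with the symbol $p_j$. Off
the diagonal its kernel $\kappa_j(x-y)$ is odd and homogeneous of degree $-2$. For
$\CP$ this kernel is
\begin{equation}\label{kappa:eq}
\kappa(x)=-\frac{i}{4\pi}\frac{\tau(x)}{|x|^3}.
\end{equation}
Localize $p$ near the points $\xi^j$, decompose dyadically in $|\xi-\xi^j|$, and
integrate by parts. This gives
\begin{equation}\label{kernel:eq}
k(x)=k_0(x)+\sum_{j=1}^Je^{i\xi^j\cdot x}k_j(x),
\end{equation}
where $k_0$ decays faster than any power, and the functions
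$k_j\in C^\infty(\R^2)$, $j\ge1$, satisfy
\[
|\partial^\alpha k_j(x)|\le C_\alpha\langle x\rangle^{-2-|\alpha|},\qquad
|k_j(x)-\kappa_j(x)|\le C|x|^{-3}\quad(|x|\ge1).
\]

Let $\CF$ be the space of functions $f(t)=F(\sqrt{t(1-t)})$, where
$F\in C^1[-\frac12,\frac12]$ is even and $F(0)=0$. For $0<q\le1$ put
\[
|f|_q=\sup_{0<y\le1/2}y^{1-q}|F'(y)| .
\]
Linear combinations of $(t(1-t))^m$, $m\ge1$, are dense in $\CF$ in each of these
norms. The map $s\mapsto f_s\in\CF$ is analytic in the strip $|\im s|<\pi$, and
\begin{equation}\label{fsnorm:eq}
|f_s|_q\le2\min(\mu,\mu^{q/2})\le C\min(s^2,1)e^{qs},\qquad s>0 .
\end{equation}
Define
\[
Y_E=\chi_EP\chi_{E^c}+\chi_{E^c}P\chi_E .
\]
If $T=\chi_EP\chi_E$ and $X=\chi_{E^c}P\chi_E$, then $X^*X=T(1-T)$. Hence for
bounded $E$
\begin{equation}\label{SY:eq}
S(f;E)=\tfrac12\tr F(Y_E),\qquad f\in\CF .
\end{equation}

\subsection{Bounds for polygons}
We extend $F$ to $\R$ continuously by constants.

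\begin{lem}\label{pert:lem}
If $A,B$ are self-adjoint operators of finite rank, then
\[
|\tr F(A+B)-\tr F(A)|\le C_q|f|_q\sum_ks_k(B)^q .
\]
\end{lem}

\begin{proof}
Add the rank one terms of the spectral decomposition of $B$ one at a time. It
then suffices to consider $B$ of rank one. By interlacing, the intervals swept by
the eigenvalues do not overlap, and their total length is $\|B\|$. The integral of
$|y|^{q-1}$ over a set of this measure is at most $C_q\|B\|^q$.
\end{proof}

\begin{lem}\label{quasi:lem}
Let a finite set $\CV$ and a set $U\subset\Z^2$ lie in the disc $|x|\le C_0L$.
Suppose that $|x-y|\ge c_0\dist(x,\CV)$ for all $x\in U$, $y\in U'$. Then
\[
\sum_ks_k(\chi_UP\chi_{U'})^q\le C\log2L,
\]
where $C$ depends only on $P,q,c_0,C_0$ and $\#\CV$.
\end{lem}

\begin{proof}
The functional $\sum s_k(\cdot)^q$ is subadditive for $q\le1$, see
\cite[Ch.~11]{BS}. Split $U$ dyadically according to $\dist(x,\CV)$. We get
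$O(\log2L)$ pieces, each of which either has a bounded number of points, or lies
in a square of side $\ell\ge1$ at a distance at least $\ell$ from $U'$. It is
enough to bound the contribution of one such square by a constant.

The term $k_0$ in \eqref{kernel:eq} gives an operator of rank $O(\ell^2)$ and norm
$O(\ell^{-\infty})$. For $j\ge1$ divide the square into $m^2$ equal squares, and on
each of them replace $k_j(x-y)$ by its Taylor polynomial in $x$ of degree $r-1$.
The resulting operator has rank at most $C_rm^2$, and the error has
Hilbert--Schmidt norm at most $C_rm^{-r}$. Thus the $k$-th singular value is
$O(k^{-r/2})$. Take $r>2/q$.
\end{proof}

\begin{lem}\label{double:lem}
For any lattice polygon $\Lambda$ and $f\in\CF$,
\[
|S(f;2L\Lambda)-2S(f;L\Lambda)|\le C|f|_q\log2L .
\]
\end{lem}

\begin{proof}
Let $\CV$ be the set of vertices of $L\Lambda$. For each side $e$ of $L\Lambda$ let
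$\mathcal D_e$ be the open rhombus with the diagonal $e$ and with a small fixed
angle at the ends of $e$. The rhombi are disjoint, and in each of them $L\Lambda$
coincides with a half-plane.

Suppose that $x\in L\Lambda$ and $y\notin L\Lambda$ do not lie in the same rhombus.
The segment $[x,y]$ meets some closed side $e$ at a point $z$. The open disc of
radius $c\dist(z,\CV)$ about $z$ lies in $\mathcal D_e$. Therefore
$|x-y|\ge c\dist(z,\CV)$, and so $|x-y|\ge c'\dist(x,\CV)$. It follows that
\[
Y_{L\Lambda}-\sum_e\chi_{\mathcal D_e}Y_{L\Lambda}\chi_{\mathcal D_e}
\]
is a finite sum of operators covered by Lemma \ref{quasi:lem} and their adjoints.
By \eqref{SY:eq} and Lemma \ref{pert:lem},
\[
S(f;L\Lambda)=\frac12\sum_e\tr F(\chi_{\mathcal D_e}Y_{L\Lambda}\chi_{\mathcal D_e})
+O(|f|_q\log2L).
\]
Apply the same argument to $2L\Lambda$, counting the midpoints of its sides as
vertices. Up to lattice translations, each operator on the right-hand side now
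appears exactly twice.
\end{proof}

\subsection{Scaling limits}\label{scal:sect}
For $u=(u_j)\in\bigoplus_{j=1}^JL^2(\R^2;\C^n)$ and $R\ge1$ define
\[
(\CJ_Ru)(x)=\sum_je^{i\xi^j\cdot x}R\int_{R^{-1}(x+[0,1)^2)}u_j(y)\,dy,\qquad x\in\Z^2 .
\]
Clearly $\|\CJ_R\|\le\sqrt J$. Let $R\to\infty$ along a sequence. We say that
uniformly bounded operators $A_R$ on the lattice \textit{converge} to $A$ if
\[
A_R\CJ_R-\CJ_RA\to0,\qquad A_R^*\CJ_R-\CJ_RA^*\to0
\]
strongly. This notion respects sums, products and uniformly norm convergent
series.

If $\hat u_j\in C_0^\infty(\R^2\setminus\{0\})$, then up to an error of norm
$O(R^{-1})$ the Fourier series of $\CJ_Ru$ is $\sum_jR\hat u_j(R(\xi-\xi^j))$.
Consequently $\CJ_R^*\CJ_R\to1$ weakly, and $P$ converges to $\bigoplus_jP_j$. Also,
$\chi_{E_R}$ converges to $\chi_E$ if $\partial E$ has measure zero and $R^{-1}E_R$
coincides with $E$ on any given compact set for large $R$.

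We say that $A_R$ \textit{converges in the Hilbert--Schmidt sense} to $A$ if
$\|A\|_2<\infty$ and $\|A_R-\CJ_RA\CJ_R^*\|_2\to0$. Approximating $A$ by operators of
finite rank, one obtains two facts. This property is preserved under
multiplication on either side by a convergent sequence. If both $A_R$ and $A'_R$
have it, then $\tr A_RA_R'\to\tr AA'$.

A \textit{word of length $m$} is a product of indicator functions and of $m$
factors, each equal to $P$ or $1-P$.

\begin{lem}\label{word:lem}
Let $U\subset\R^2$ be bounded, let $\dist(RU,E)\ge\delta R$ with $\delta>0$, and let
$\mathsf W$ be a word of length $m\ge1$. Then
\[
\|\chi_{RU}\mathsf W\chi_E\|_2\le Cm^2,
\]
where $C$ depends only on $P$, $\delta$ and the diameter of $U$. If $U$ is fixed and
all the indicator functions in this product converge, then the product converges
in the Hilbert--Schmidt sense.
\end{lem}

\begin{proof}
Let $U_i=\{x:\dist(x,U)\le i\delta/(m+1)\}$, $0\le i\le m$. For $i=1,\dots,m$ in
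turn, insert $1=\chi_{RU_i}+\chi_{RU_i^c}$ after the $i$-th factor $P$ or $1-P$,
continuing only with the first term. Since $RU_m$ does not meet $E$, the product
becomes a sum of $m$ terms. In the $i$-th term the operator
$\chi_{RU_{i-1}}P\chi_{RU_i^c}$ is multiplied on both sides by contractions. Its
Hilbert--Schmidt norm is at most $Cm$, because $|k(x)|\le C\langle x\rangle^{-2}$. It
converges in the Hilbert--Schmidt sense by \eqref{kernel:eq} and dominated
convergence for the rescaled kernels.
\end{proof}

\section{The corner term}\label{corner:sect}

\subsection{Asymptotics for general test functions}
A \textit{lattice wedge} is a sector, other than a half-plane, bounded by two
distinct rays through non-zero lattice points. Let $W_v$ be the wedge which
coincides with $\Lambda-v$ near the origin. For disjoint bounded sets put
\begin{multline}\label{I:eq}
I(\Lambda_1,\Lambda_2|\Lambda_0)=S(f;\Lambda_1\cup\Lambda_0)+S(f;\Lambda_0\cup\Lambda_2)\\
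-S(f;\Lambda_1\cup\Lambda_0\cup\Lambda_2)-S(f;\Lambda_0).
\end{multline}

\begin{prop}\label{exist:prop}
There are linear functionals $\GB=\GB(\,\cdot\,;\Lambda)$ and $\GA(\,\cdot\,;W)$ on
$\CF$, bounded in each norm $|\cdot|_q$, such that
\begin{gather}
S(f;L\Lambda)=\GB(f)L-\log L\sum_v\GA(f;W_v)+o(\log L),\label{exist:eq}\\
|S(f;L\Lambda)-\GB(f)L|\le C|f|_q\log2L,\label{apriori:eq}
\end{gather}
and $\GA(f;W)=\GA(f;-W)=\GA(f;W^c)$.

Let $W$ be the convex wedge spanned by $e_1,e_2\in\Z^2$, and let
\begin{equation}\label{par:eq}
\Lambda_0=\{t_1e_1+t_2e_2:0\le t_1,t_2<L\},\qquad\Lambda_i=\Lambda_0-Le_i,\ i=1,2 .
\end{equation}
Then, with some number $b$,
\begin{equation}\label{four:eq}
I(\Lambda_1,\Lambda_2|\Lambda_0)=bL+2\GA(f;W)\log L+o(\log L).
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1. Locality.} Let $f(t)=(t(1-t))^m$ and
$\rho_E(x)=\frac12\tr_{\C^n}Y_E^{2m}(x,x)$. Then $S(f;E)=\sum_x\rho_E(x)$, and
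\begin{equation}\label{rho:eq}
0\le\rho_E(x)\le\tfrac12\|Y_E\chi_{\{x\}}\|_2^2
\le C\langle\dist(x,\partial E)\rangle^{-2}.
\end{equation}
Let $U$ be a set of diameter at most $CR$, and let $U'$ be its $cR$-neighbourhood.
We have
\begin{multline*}
\chi_U\bigl(Y_E^{2m}-(\chi_{U'}Y_E\chi_{U'})^{2m}\bigr)\chi_U\\
=\sum_{i=1}^{2m-1}\bigl[\chi_U(Y_E\chi_{U'})^{i-1}Y_E(1-\chi_{U'})\bigr]
\bigl[(1-\chi_{U'})Y_E^{2m-i}\chi_U\bigr].
\end{multline*}
Lemma \ref{word:lem} applies to the first bracket and to the adjoint of the
second. Hence, if $E\cap U'=E'\cap U'$, then
\begin{equation}\label{local:eq}
\sum_{x\in U}\bigl(\rho_E(x)-\rho_{E'}(x)\bigr)=O(1).
\end{equation}
If the rescaled sets converge as in Sect.~\ref{scal:sect}, this sum has a limit,
expressed through the $P_j$ and the limit sets. When $U'$ does not meet
$\partial E$, we may take $E'=\varnothing$ or $E'=\R^2$, so that $\rho_{E'}=0$.

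\textit{Step 2. Subtraction of the sides.} For a side $e$ of $\Lambda$ let $H_e$ be
the half-plane which coincides with $\Lambda$ near the interior points of $e$. Let
$\Sigma_e$ be the half-open strip over $e$, perpendicular to $e$. By
\eqref{rho:eq} and periodicity along $e$, the sum of $\rho_{LH_e}$ over $L\Sigma_e$
is finite and exactly proportional to $L$. So
\[
S(f;L\Lambda)=\GB(f)L+\sum_x\Delta(x),\qquad
\Delta=\rho_{L\Lambda}-\sum_e\chi_{L\Sigma_e}\rho_{LH_e}.
\]
For $x\in\Sigma_e$ the distance to $\partial H_e$ equals the distance to $e$.

By \eqref{rho:eq}, the region $|x|\ge CL$ contributes $O(1)$ to $\sum\Delta(x)$. Here
we use that $\|Y_{L\Lambda}\chi_{\{x\}}\|_2^2\le CL^2|x|^{-4}$ in this region. The part
of the disc $|x|\le CL$ at a distance at least $cL$ from the vertices also
contributes $O(1)$. Indeed, it splits into finitely many pieces, each lying either
close to one side or far from all sides, and \eqref{local:eq} applies with $R=L$.

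It remains to consider the shells $R\le|x-Lv|<eR$, where
$R=1,e,e^2,\dots$ and $R\le cL$. Divide a shell into two thin sectors around the
sides meeting at $Lv$, and the rest. In the thin sector around a side $e$ apply
\eqref{local:eq} to $\rho_{L\Lambda}-\rho_{LH_e}$. All the other terms of $\Delta$ are
summed over sets at a distance at least $cR$ from the relevant boundary, and the
sides not adjacent to $v$ contribute $O(R^2/L^2)$. Thus the sum of $\Delta$ over
the shell is bounded, and it has a limit as $R\to\infty$, $L/R\to\infty$. The limit
depends only on $f$, $P$ and $W_v$; call it $-\GA(f;W_v)$. As there are
$\log L+O(1)$ shells, \eqref{exist:eq} follows for polynomials.

Passing to the complement does not change $Y_E$. Since the $\kappa_j$ are odd, the
inversion $x\mapsto-x$ changes the limit operators $Y$ only by a sign. This proves
the symmetries of $\GA$.

Let $W'$ be spanned by $-e_1,e_2$. In \eqref{four:eq} three of the four polygons are
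parallelograms, with the corner sum $2\GA(f;W)+2\GA(f;W')$. The fourth is L-shaped,
with the corner sum $4\GA(f;W)+2\GA(f;W')$. This gives \eqref{four:eq} for
polynomials.

\textit{Step 3. Extension to $\CF$.} For polynomials we can now write
\[
\GB(f)L-S(f;L\Lambda)=\sum_{i\ge0}2^{-i-1}
\bigl(S(f;2^{i+1}L\Lambda)-2S(f;2^iL\Lambda)\bigr),
\]
so Lemma \ref{double:lem} gives \eqref{apriori:eq}. Taking $L=1$ we see that $\GB$ is
bounded. The functional $\GA(\,\cdot\,;W)$ is bounded by \eqref{apriori:eq} and
\eqref{four:eq}. All the statements extend to $\CF$ by density.
\end{proof}

\subsection{Two crossing half-planes}
In this subsection $f=f_s$ with $s>0$. Put $\Gt(s,\theta)=\Tr_0G^2$.

\begin{lem}\label{cross:lem}
The quantity \eqref{I:eq} is non-negative for all disjoint bounded sets.

Let $W_1,W_0,W_2$ be consecutive disjoint sectors such that $W_1\cup W_0$ and
$W_0\cup W_2$ are half-planes, up to boundary rays. Let $\mathcal O$ be a bounded
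neighbourhood of the origin, $\Lambda_i=L(W_i\cap\mathcal O)$, and let $\theta_j$ be
the angle of $(V_j^T)^{-1}W_0$. Then
\begin{equation}\label{cross:eq}
\lim_{L\to\infty}\frac{I(\Lambda_1,\Lambda_2|\Lambda_0)}{\log L}
=2\sum_{j=1}^J\Ga(s,\theta_j).
\end{equation}
For all $\theta\in(0,\pi)$ the series \eqref{a:eq} converges, and
\begin{equation}\label{sand:eq}
0\le\Gt(s,\theta)\le\Ga(s,\theta)\le(1+s)\Gt(s,\theta).
\end{equation}
\end{lem}

\begin{proof}
Let $M=1+\lambda P$ and $M'=1+\lambda(1-P)$. Denote by $M_E$, $M'_E$ their
compressions to $\ell^2(E\cap\Z^2;\C^n)$. Since
$(1+\lambda t)(1+\lambda(1-t))=e^s(1+\mu t(1-t))$,
\[
S(f_s;E)=\log\det M_E+\log\det M_E'-ns\,\#(E\cap\Z^2).
\]
The last term cancels in \eqref{I:eq}. The projection $1-P$ is a Dirac projection
with the matrices $-V_j$, and hence with the same angles. So it suffices to study
the contribution of $M$.

Let $N=(N_{ik})_{i,k=1,2}$ be the Schur complement of $M_{\Lambda_0}$ in
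$M_{\Lambda_1\cup\Lambda_0\cup\Lambda_2}$. The bounds $1\le M\le e^s$ are inherited by
compressions and by Schur complements. The contribution of $M$ to \eqref{I:eq} is
\begin{gather*}
\log\frac{\det N_{11}\det N_{22}}{\det N}=-\log\det(1-Z),\\
Z=K_{12}K_{21},\qquad K_{ik}=N_{ik}N_{kk}^{-1}.
\end{gather*}
The operator $Z$ is similar, by means of $N_{11}^{1/2}$, to
\[
N_{11}^{-1/2}N_{12}N_{22}^{-1}N_{21}N_{11}^{-1/2}.
\]
This operator lies between $0$ and $1-e^{-s}$, because
$N_{11}-N_{12}N_{22}^{-1}N_{21}\ge1$. Consequently
\begin{gather}
0\le\tr Z\le-\log\det(1-Z)\le(1+s)\tr Z,\label{sandL:eq}\\
\|(K_{21}K_{12})^m\|\le e^{s/2}(1-e^{-s})^m,\label{power:eq}
\end{gather}
where in \eqref{power:eq} we interchanged the indices. In particular $I\ge0$.

Block inversion of $M_{\Lambda_k\cup\Lambda_0}$ shows that for $i\neq k$
\begin{equation}\label{Kik:eq}
K_{ik}=\lambda\chi_{\Lambda_i}PM_{\Lambda_k\cup\Lambda_0}^{-1}\chi_{\Lambda_k}.
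\end{equation}
The point of this formula is that it contains only the sets $\Lambda_k\cup\Lambda_0$,
which look like half-planes near the origin. We have
\[
M_E^{-1}=e^{-s}\sum_{m\ge0}(1-e^{-s})^m\bigl(\chi_E(1-P)\chi_E\bigr)^m,
\]
so $K_{ik}$ is a series of words with exponentially decaying coefficients.

The shell $U_R=\Lambda_1\cap\{R\le|x|<eR\}$ is at a distance at least $cR$ from
$\Lambda_2$. By Lemma \ref{word:lem}, the operators $\chi_{U_R}K_{12}$ and
$K_{21}\chi_{U_R}$ have bounded Hilbert--Schmidt norms, and they converge in the
Hilbert--Schmidt sense as $R\to\infty$, $L/R\to\infty$. In view of \eqref{power:eq},
\[
\tr\chi_{U_R}Z^m\chi_{U_R}
=\tr\,(\chi_{U_R}K_{12})(K_{21}K_{12})^{m-1}(K_{21}\chi_{U_R})
\]
is $O((1-e^{-s})^m)$ uniformly in $R,L$, and it converges to $\sum_j\Tr_0Z_j^m$.
Here $Z_j$ is built as in \eqref{Kik:eq} from $P_j$ and the sectors $W_i$.

The block $p_j^0$ acts pointwise and contributes nothing to $Z_j$. In the other
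block, the substitution $x\mapsto(V_j^T)^{-1}x$ turns $P_j$ into $\CP$. It does not
affect $\Tr_0$, since $U\mapsto\tr\chi_UZ_j^m\chi_U$ is a dilation invariant measure,
so that the annulus can be replaced by any other bounded fundamental domain
separated from the origin. The operator $\CP$ is invariant under rotations and
reflections, combined with unitary maps of $\C^2$. Thus we may assume that the
sectors are \eqref{sectors:eq} with $\theta=\theta_j$. Then the limit of $K_{21}$ is
$\chi_{W_2}K\chi_{W_1}$, the limit of $K_{12}$ is its conjugate by $\CR$, and
$Z_j=G^2$.

Summation over $m$ and over the $\log L+O(1)$ shells gives \eqref{cross:eq}. For the
model \eqref{model:eq} with $V=1$ the angle $\theta_1$ can be arbitrary. This yields
the convergence of \eqref{a:eq}, and \eqref{sand:eq} follows from
\eqref{sandL:eq}.
\end{proof}

\subsection{Proof of Theorem \ref{det:thm}}
The sets \eqref{par:eq} are of the form considered in Lemma \ref{cross:lem}.
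Comparing \eqref{four:eq} with \eqref{cross:eq}, we get
\begin{equation}\label{ident:eq}
\GA(f_s;W)=\sum_j\Ga(s,\theta_j),\qquad s>0,
\end{equation}
for convex lattice wedges, and then for all lattice wedges by passing to the
complement. Given $\theta\in(0,\pi)$, choose $V$ in \eqref{model:eq} so that the
image of the first quadrant $W$ has the angle $\theta$. Then
$\Ga(s,\theta)=\GA(f_s;W)$. This provides the analytic continuation in $s$, and by
\eqref{fsnorm:eq} also the bound
\begin{equation}\label{abound:eq}
\Ga(s,\theta)\le C_{q,\theta}\min(s^2,1)e^{qs},\qquad s>0,\ 0<q\le1 .
\end{equation}
By analyticity \eqref{ident:eq} holds in the whole strip, and the required
asymptotics is \eqref{exist:eq}.

To prove monotonicity, use the model \eqref{model:eq} with $V=1$. Let $\Lambda_i$ and
$\Lambda_i'$ be the intersections of the disc $|x|<L$ with half-open versions of the
sectors \eqref{sectors:eq}, for the angles $\e<\e'$ respectively. Then
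$\Lambda_1'=\Lambda_1\cup E_1$, $\Lambda_0=E_1\cup\Lambda_0'$ and
$\Lambda_2'=\Lambda_2\cup E_2$, with disjoint unions. By \eqref{I:eq},
\[
I(\Lambda_1',\Lambda_2'|\Lambda_0')=I(\Lambda_1,\Lambda_2|\Lambda_0)
+I(E_1,\Lambda_2|\Lambda_0')+I(\Lambda_1',E_2|\Lambda_0'\cup\Lambda_2).
\]
All the terms are non-negative, so \eqref{cross:eq} gives
$\Ga(s,\pi-\e')\ge\Ga(s,\pi-\e)\ge0$. \qed

\section{Proof of the main theorems}\label{proof:sect}

\subsection{The half-plane kernel}
Let $x=(x_1,-u)$ and $y=(y_1,v)$ with $u,v>0$, and let $z=x_1-y_1$. Put
$\Pi_\pm=\frac12(1\pm\tau_3)$ and
\begin{gather*}
B_\pm=\pm u\Pi_\pm\mp v\Pi_\mp-z\tau_1\Pi_\pm,\\
X_b=\frac i{4\pi}\,
\frac{e^{b/2}B_++e^{-b/2}B_-}{(z^2+u^2+v^2+2uv\cosh b)^{3/2}} .
\end{gather*}
By \eqref{kappa:eq}, $X_0=\kappa(x-y)$. Define $D>0$ and $w\in(0,1]$ by
\begin{equation}\label{Dw:eq}
D^2(1+w^2)=z^2+u^2+v^2,\qquad D^2w=uv .
\end{equation}
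Let $\mathcal C$ be the positively oriented boundary of the $1$-neighbourhood of
$[0,\infty)$ in $\C$.

\begin{lem}\label{K:lem}
For $s>0$ and small $c>0$ the operator $K$ in \eqref{KG:eq} has the kernel
\begin{equation}\label{K1:eq}
K(x,y)=\lambda X_0+\frac{i\mu}{4\pi}\int_{\im b=-c}\frac{e^{i\nu b}X_b}{\sinh(b/2)}\,db .
\end{equation}
If $w\le1/4$, then
\begin{equation}\label{K2:eq}
K(x,y)=-\frac{\sinh\pi\nu}{4\pi^2D^3}\sum_\pm w^{\mp i\nu}\int_{\mathcal C}
\frac{e^{\pm i\nu t}\,(B_\pm-we^{-t}B_\mp)\,dt}
{(1+we^{-t})(1-e^t)^{3/2}(1-w^2e^{-t})^{3/2}} .
\end{equation}
\end{lem}

\begin{proof}
Take the Fourier transform in the first variable, and fix $\xi_1\ne0$. Let
$m=|\xi_1|$, and let $T$ and $X$ be the fibres of $\chi_H\CP\chi_H$ and
$\chi_{H^c}\CP\chi_H$. The matrix $\Theta=i\tau_3-(\sgn\xi_1)\tau_1$ satisfies
$\Theta^2=0$ and $\Theta\tau_3\Theta=2i\Theta$. Under the substitution
$\xi_2=-im\cosh\beta$, $\im\beta=-\pi/2$, with the real line of $\xi_2$ and this line
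both oriented from left to right, we have
\begin{equation}\label{subst:eq}
\int(\cdots)\,p_*(\xi)\,d\xi_2
=\frac m2\int(\cdots)\,e^{\beta\tau_3/2}\Theta e^{\beta\tau_3/2}\,d\beta .
\end{equation}
Moving the contour to the real line, we find that the kernel of $X$ is
\[
X(u,v)=\frac m{4\pi}\int_\R e^{-mu\cosh\beta}e^{\beta\tau_3/2}g_\beta(v)\,d\beta,\qquad
g_\beta(v)=\Theta e^{\beta\tau_3/2}e^{-mv\cosh\beta}.
\]
As a function of $\beta$ with values in $L^2(0,\infty)$, $g_\beta$ is analytic, and it
is bounded in every closed substrip of $|\im\beta|<\pi/2$.

Let $T$ act on the rows of $g_\beta$ from the right. For $v>0$,
\[
(g_\beta T)(v)=\frac1{2\pi}\int_\R
\frac{e^{-i\xi_2v}\,\Theta e^{\beta\tau_3/2}p_*(\xi)}{m\cosh\beta-i\xi_2}\,d\xi_2 .
\]
Use \eqref{subst:eq} with the variable $\beta'$, and the identities
\begin{gather*}
\Theta e^{(\beta+\beta')\tau_3/2}\Theta=2i\sinh\tfrac{\beta+\beta'}2\;\Theta,\\
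\cosh\beta-\cosh\beta'=2\sinh\tfrac{\beta+\beta'}2\,\sinh\tfrac{\beta-\beta'}2 .
\end{gather*}
After moving the contour to $\im\beta'=\im\beta-c$ we obtain
$g_\beta T=(\CK_0g)_\beta$, where
\[
(\CK_\nu g)_\beta=-\frac i{4\pi}\int_{\im b=-c}\frac{e^{i\nu b}g_{\beta+b}}{\sinh(b/2)}\,db .
\]
The convolution $\CK_\nu$ multiplies $e^{-i\omega\beta}$ by $\phi(\omega-\nu)$, where
$\phi(\omega)=(1+e^{2\pi\omega})^{-1}$. One checks that
\[
\bigl(1-\lambda e^{-s}\phi(\omega-\nu)\bigr)\bigl(1+\lambda\phi(\omega)\bigr)=1 .
\]
The convolution kernels are integrable on the shifted lines and are determined by
these multipliers. Therefore $(1-\lambda e^{-s}\CK_\nu)(1+\lambda\CK_0)g=g$, that is,
\[
g_\beta(1+\lambda T)^{-1}=g_\beta-\lambda e^{-s}(\CK_\nu g)_\beta .
\]
Hence the fibre of $K=\lambda X(1+\lambda T)^{-1}$ is given by \eqref{K1:eq} with $X_b$
replaced by
\[
\frac m{4\pi}\int_\R e^{-m(u\cosh\beta+v\cosh(\beta+b))}
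e^{\beta\tau_3/2}\Theta e^{(\beta+b)\tau_3/2}\,d\beta .
\]
For real $b$ define $\varrho>0$ and $\beta_0$ by $\varrho e^{\pm\beta_0}=u+ve^{\pm b}$.
The exponent equals $-m\varrho\cosh(\beta+\beta_0)$. Shifting $\beta$ and inverting the
Fourier transform in $\xi_1$, we get
\[
e^{-\beta_0\tau_3/2}\,\kappa(z,-\varrho)\,e^{(b-\beta_0)\tau_3/2}=X_b .
\]
This identity extends to $\im b=-c$ by analyticity. The integrals in $\xi_1$ and $b$
converge absolutely, and \eqref{K1:eq} follows.

Denote the integrand in \eqref{K1:eq} by $\Phi(b)$. By \eqref{Dw:eq},
\[
z^2+u^2+v^2+2uv\cosh b=D^2(1+we^b)(1+we^{-b}).
\]
Between the lines $\im b=-c$ and $\im b=2\pi-c$ the function $\Phi$ has a pole at
$b=0$ with the residue $2X_0$, and two cuts $b=i\pi\pm(\log w^{-1}+t)$, $t\ge0$. It
decays exponentially as $|\re b|\to\infty$, and $\Phi(b+2\pi i)=e^{-s}\Phi(b)$. So
\[
(1-e^{-s})\int_{\im b=-c}\Phi\,db=4\pi iX_0+\int_{\rm cuts}\Phi\,db,
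\]
where the last integral is taken around the cuts in the positive direction. Since
$\mu/(1-e^{-s})=\lambda$, the terms with $X_0$ in \eqref{K1:eq} cancel. Substituting
$b=i\pi\pm(\log w^{-1}+t)$, $t\in\mathcal C$, and using
$\lambda e^{-\pi\nu}=2\sinh\pi\nu$, we arrive at \eqref{K2:eq}.
\end{proof}

We parametrize two points $y,y'\in W_1$ by their moduli $r,r'$ and their arguments
$\e\alpha,\e\alpha'$, where $0<\alpha,\alpha'<1$. Put
\[
\zeta=(1-\alpha)\alpha'\frac{rr'}{(r+r')^2},\qquad
c_\pm=\frac{\sinh\pi\nu}{\pi^{3/2}}\,\frac{\Gamma(\frac32\mp i\nu)}{\Gamma(1\mp i\nu)} .
\]

\begin{lem}\label{G:lem}
There is an $\e_0\in(0,\pi/2)$ such that for $0<\e\le\e_0$ the kernel of $G$ is
\begin{equation}\label{G:eq}
G(y,y')=(r+r')^{-2}\sum_\pm(\e^2\zeta)^{\mp i\nu}G_\pm(\e).
\end{equation}
The matrices $G_\pm(\e)$ depend also on $\alpha,\alpha',r/r'$ and $\nu$. They are
analytic for complex $|\e|\le\e_0$, $|\im\nu|<1/2$, and are bounded there by
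$Ce^{C|\nu|}$ with an absolute constant $C$. Moreover,
\begin{equation}\label{G0:eq}
G_\pm(0)=ic_\pm\tau_3\tau_1\Pi_\pm,\qquad \Pi_\pm G_\pm(\e)\Pi_\mp=O(\e^2),
\end{equation}
uniformly in $\alpha,\alpha',r/r'$ and locally uniformly in $\nu$.
\end{lem}

\begin{proof}
We have $G(y,y')=\tau(\mathbf e)K(y^*,y')$, where
$\tau(\mathbf e)=\tau_3\cos\frac\e2-\tau_1\sin\frac\e2$. For the pair $(y^*,y')$,
\begin{gather*}
u=r\sin(\e(1-\alpha)),\qquad v=r'\sin(\e\alpha'),\\
z=-r\cos(\e(1-\alpha))-r'\cos(\e\alpha').
\end{gather*}
By homogeneity we may assume that $r+r'=1$. Then \eqref{Dw:eq} shows that $D$ and
$w/(\e^2\zeta)$ are analytic in $\e$ in a fixed disc, and are equal to $1+O(\e^2)$
uniformly in the other variables. Now \eqref{G:eq}, the analyticity and the bound
are read off from \eqref{K2:eq}.

At $\e=0$ we have $w=0$ and $B_\pm=\tau_1\Pi_\pm$. Euler's beta integral in Hankel's
form gives
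\[
\int_{\mathcal C}\frac{e^{\pm i\nu t}\,dt}{(1-e^t)^{3/2}}
=2i\,\frac{\Gamma(-\frac12)\Gamma(\frac32\mp i\nu)}{\Gamma(1\mp i\nu)},
\]
which is the first formula in \eqref{G0:eq}. For the second, note that $w=O(\e^2)$
and $\Pi_\pm\tau(\mathbf e)B_\pm\Pi_\mp=\mp v\,\Pi_\pm\tau(\mathbf e)\Pi_\mp=O(\e^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{flat:thm}}
By symmetry we may assume that $\theta=\pi-\e<\pi$.

\textit{Step 1. The limit.} Let $\nu$ range over a rectangle $|\re\nu|<\nu_1$,
$|\im\nu|<\nu_0$, with arbitrary $\nu_1>1$ and $\nu_0<1/2$. Define $G$ for such $\nu$ by
\eqref{G:eq}. The operator $\tilde G=\e^{-i\nu\tau_3}G\,\e^{i\nu\tau_3}$ has the same
traces $\Tr_0G^{2m}$. This conjugation multiplies the blocks $\Pi_\mp G\Pi_\pm$ by
$\e^{\pm2i\nu}$ and does not change the diagonal blocks. The diagonal blocks of
$G_\pm(\e)$ are $O(\e)$. Hence, by \eqref{G0:eq},
\begin{equation}\label{tG:eq}
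\tilde G(y,y')=(r+r')^{-2}\sum_\pm\zeta^{\mp i\nu}\bigl(G_\pm(0)+O(\e^{1-2\nu_0})\bigr).
\end{equation}
In particular $|\tilde G(y,y')|\le C(r+r')^{-2}\zeta^{-\nu_0}$.

The area element on $W_1$ is $\e r\,dr\,d\alpha$. The majorant is a product of square
integrable functions of $\alpha$ and $\alpha'$ and of a homogeneous kernel in $r,r'$.
The latter is bounded on $L^2(r\,dr)$ by the Schur test with the weight $r^{-1}$, and
it is square integrable in one variable when the other is fixed. Thus, with
$\chi=\chi_{\{1\le|x|<e\}}$,
\[
\|\tilde G\|+\|\chi\tilde G\|_2+\|\tilde G\chi\|_2\le C\e,\qquad
|\Tr_0G^{2m}|\le(C\e)^{2m}.
\]
For small $\e$ the series \eqref{a:eq} therefore defines an analytic function of $\nu$
in the rectangle. By uniqueness it coincides with the continuation of
$\Ga(s,\pi-\e)$ constructed in Theorem \ref{det:thm}. So
$\Ga(s,\pi-\e)=\Tr_0G^2+O(\e^4)$, uniformly in the rectangle.

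By homogeneity, $\e^{-2}\Tr_0G^2$ is the integral of
$\tr_{\C^2}\tilde G(y,y')\tilde G(y',y)$ at $r=1$ with respect to
$r'dr'\,d\alpha\,d\alpha'$. We have $G_\pm(0)^2=0$ and $\tr G_+(0)G_-(0)=c_+c_-$. Using
\eqref{tG:eq} and dominated convergence, we obtain
\begin{align*}
\lim_{\e\to0}\e^{-2}\Tr_0G^2
&=2c_+c_-\int_0^\infty\frac{r'dr'}{(1+r')^4}
\prod_\pm\int_0^1\Bigl(\frac\alpha{1-\alpha}\Bigr)^{\pm i\nu}d\alpha\\
&=\frac{c_+c_-}3\Bigl(\frac{\pi\nu}{\sinh\pi\nu}\Bigr)^2 .
\end{align*}
The reflection formula for the gamma function gives
\[
c_+c_-=\frac{(\frac14+\nu^2)\sinh^3\pi\nu}{\pi^3\nu\cosh\pi\nu},
\]
and \eqref{flat:eq} follows.

\textit{Step 2. The bound for $s\le2\pi$.} For small $\e$ the function
$\e^{-2}\Ga(s,\pi-\e)$ is analytic and uniformly bounded in a complex neighbourhood of
$[0,2\pi]$. It is even in $s$ and vanishes at $s=0$, because the same is true of
$f_s$. Hence it is $O(s^2)$. For the remaining values $\e\le\pi/2$ use monotonicity in
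$\theta$ and \eqref{abound:eq} with $\theta=\pi/2$.

\textit{Step 3. The bound for $s\ge2\pi$.} Now $\nu\ge1$. Fix $q\in(0,1]$ and an integer
$m\ge1$. In this step $C$ may depend on $q$ and $m$. By \eqref{sand:eq}, monotonicity
and \eqref{abound:eq},
\begin{equation}\label{tb:eq}
0\le\Gt(s,\pi-\e)\le\Ga(s,\pi/2)\le Ce^{qs},\qquad0<\e\le\pi/2 .
\end{equation}
On the other hand, $|\zeta^{i\nu}|=1$, so Lemma \ref{G:lem} implies that
\[
\Gt(s,\pi-\e)=\e^2\sum_{l=-1}^1\e^{4il\nu}\Psi_l(\e),\qquad0<\e\le\e_0,
\]
where the $\Psi_l$ are analytic and bounded by $Ce^{C_0s}$ for $|\e|\le\e_0$. It is
essential that $C_0$ is an absolute constant.

Put $\e_1=\frac12\e_0e^{-C_0s/m}$, and replace each $\Psi_l$ by its Taylor polynomial of
degree $m-1$. For $0<\e\le\e_1$ this gives
\[
|\Gt(s,\pi-\e)-Q(\e)|\le C\e^2,\qquad
Q(\e)=\sum_{k=2}^{m+1}\sum_{l=-1}^1c_{kl}\,\e^{k+4il\nu}.
\]
By \eqref{tb:eq}, $|Q|\le Ce^{qs}$ on $(0,\e_1]$. Evaluate $Q$ at the points
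$\e_1e^{-j/(8\nu)}$, $j=0,\dots,3m-1$. We get a Vandermonde system for the $3m$ numbers
$c_{kl}\e_1^{k+4il\nu}$. Its nodes $\exp(-(k+4il\nu)/(8\nu))$ lie in the unit disc, at
mutual distances at least $c/\nu$. The Lagrange interpolation formula therefore yields
\[
|c_{kl}|\,\e_1^k\le C\nu^{3m}e^{qs}.
\]
Since $k\ge2$, it follows that
\[
\Gt(s,\pi-\e)\le C\nu^{3m}e^{qs}(\e/\e_1)^2,\qquad0<\e\le\e_1 .
\]
For $\e_1\le\e\le\pi/2$ the same bound follows directly from \eqref{tb:eq}. Finally, by
\eqref{sand:eq},
\[
\Ga(s,\pi-\e)\le Cs^{3m+1}e^{(q+2C_0/m)s}\e^2 .
\]
Choosing $q$ and $m$ with $q+2C_0/m<\eta$, we obtain \eqref{dom:eq}. \qed

\subsection{Proof of Theorems \ref{corner:thm} and \ref{main:thm}}
Write $\gamma=2m+\delta$ with an integer $m\ge0$ and $-1<\delta\le1$, and put
$s_k=i\pi(\gamma-1-2k)/\gamma$ for $0\le k<m$. These points lie in the strip
$|\im s|<\pi$. Define a signed measure on $(0,\infty)\cup\{s_0,\dots,s_{m-1}\}$ by
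\[
d\sm_\gamma=\frac1{1-\gamma}\Bigl(\sum_{k=0}^{m-1}\delta_{s_k}
+\frac{\gamma\sin\pi\gamma}{2\pi}\,\frac{ds}{\cosh\gamma s+\cos\pi\gamma}\Bigr),\qquad
d\sm_1=\frac{ds}{4\sinh^2(s/2)},
\]
where $\delta_{s_k}$ is the unit mass at $s_k$. It is positive for $\gamma\le1$. For
$\eta<\gamma$ the function $\min(s^2,1)e^{\eta s}$ is $|\sm_\gamma|$-integrable on
$(0,\infty)$.

\begin{lem}\label{rep:lem}
For all $\gamma>0$ and $t\in[0,1]$ we have $h_\gamma(t)=\int f_s(t)\,d\sm_\gamma(s)$.
\end{lem}

\begin{proof}
Let $\gamma\ne1$ and $t=(1+e^x)^{-1}$. Then
\begin{gather*}
f_s=\log\frac{\cosh\frac{x+s}2\cosh\frac{x-s}2}{\cosh^2\frac x2},\\
(1-\gamma)h_\gamma=\log\Bigl(2\cosh\frac{\gamma x}2\Bigr)-\gamma\log\Bigl(2\cosh\frac x2\Bigr).
\end{gather*}
The Fourier transform of $(\log\cosh\frac x2)''$ is $\pi\omega/\sinh\pi\omega$. So after
taking the Fourier transform in $x$, the claim becomes
\[
\gamma-\frac{\sinh\gamma y}{\sinh y}=2(1-\gamma)\int(1-\cos s\omega)\,d\sm_\gamma(s),
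\qquad y=\frac{\pi\omega}\gamma .
\]
This follows from the telescoping sum
\[
2\sum_{k=0}^{m-1}\cos s_k\omega=\frac{\sinh\gamma y-\sinh\delta y}{\sinh y}
\]
and the classical integral
\[
\frac{\gamma\sin\pi\delta}\pi\int_0^\infty\frac{\cos s\omega\,ds}{\cosh\gamma s+\cos\pi\delta}
=\frac{\sinh\delta y}{\sinh y},\qquad|\delta|<1,
\]
used at $\omega$ and at $\omega=0$. For $\delta=1$ the sum alone suffices. The case
$\gamma=1$ is obtained by letting $\gamma\uparrow1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corner:thm}]
By Lemma \ref{rep:lem}, $S(h_\gamma;L\Lambda)=\int S(f_s;L\Lambda)\,d\sm_\gamma(s)$. Take
$q<\min(\gamma,1)$. By \eqref{apriori:eq} and \eqref{fsnorm:eq}, the functions $\GB(f_s)$
and
\[
\frac{S(f_s;L\Lambda)-\GB(f_s)L}{\log2L}
\]
have an $|\sm_\gamma|$-integrable majorant independent of $L$. Theorem \ref{det:thm} and
dominated convergence give the result, with
\begin{equation}\label{agamma:eq}
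a_\gamma(\theta)=\int\Ga(s,\theta)\,d\sm_\gamma(s).
\end{equation}
This integral converges by \eqref{abound:eq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:thm}]
Use \eqref{dom:eq} with $\eta<\gamma$. By \eqref{agamma:eq}, \eqref{flat:eq} and dominated
convergence, the limit $\sigma_\gamma$ exists and equals $\int\varsigma\,d\sm_\gamma$.

To evaluate it, regard test functions as functions of $\omega$ through
$t=(1+e^{2\pi\omega})^{-1}$, and put
\[
\sigma(f)=-\frac1{2\pi^2}\int_0^\infty\omega^2\coth(\pi\omega)\,\partial_\omega f\,d\omega .
\]
The addition formula for $\tanh$ gives
\[
\coth(\pi\omega)\,\partial_\omega f_s
=-\pi\tanh\pi\nu\,\bigl(\tanh\pi(\omega+\nu)-\tanh\pi(\omega-\nu)\bigr).
\]
Furthermore,
\begin{align*}
\int_0^\infty\omega^2\bigl(\tanh\pi(\omega+\nu)-\tanh\pi(\omega-\nu)\bigr)d\omega
&=\frac12\int_{-\nu}^\nu\int_\R\frac{\pi\omega^2\,d\omega\,db}{\cosh^2\pi(\omega+b)}\\
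&=\frac{\nu+4\nu^3}6 .
\end{align*}
Hence $\sigma(f_s)=\varsigma(s)$ for real $s$, and then for $|\im s|<\pi$ by analyticity.
For $s,\omega>0$ the derivative $\partial_\omega f_s$ has constant sign, so Fubini's theorem
and Lemma \ref{rep:lem} show that $\sigma_\gamma=\sigma(h_\gamma)$. Since
\[
\partial_\omega h_\gamma=\frac{\pi\gamma}{1-\gamma}(\tanh\pi\gamma\omega-\tanh\pi\omega),
\qquad\partial_\omega h_1=-\frac{\pi^2\omega}{\cosh^2\pi\omega},
\]
we obtain \eqref{sigma:eq} for $\gamma\ne1$, and
\[
\sigma_1=\int_0^\infty\frac{\omega^3\,d\omega}{\sinh2\pi\omega}=\frac1{128}.
\]

If $\gamma\le1$, then $\sm_\gamma$ is a positive measure on $(0,\infty)$, so $a_\gamma$ is
non-increasing on $(0,\pi)$ by Theorem \ref{det:thm}. Since $\sigma_\gamma>0$, it is positive
near $\pi$, and hence on all of $(0,\pi)$.
\end{proof}

\end{document}
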